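\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\noin}{\noindent}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\eop}{\,\,\,$\bigcirc$}

\begin{document}

\title{On bounded groups of compact perturbations of the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noin We prove that a bounded group $G$ of operators in a Hilbert space is similar to a unitary group in each of the following cases:

\noin a) every element of $G$ is the sum of a scalar and a compact operator;

\noin b) $G$ is irreducible and contains one non-scalar operator of this form.

No amenability of $G$ and no rate of decay of the singular values is assumed. Both results come from a fixed point theorem for affine actions on Hermitian forms.
\end{abstract}

\section*{INTRODUCTION}

Let $H$ be a complex Hilbert space with norm $|\cdot|$, and let ${\cal K}$ be the ideal of compact operators in $H$. A group $G\subset {\rm GL}(H)$ is {\it bounded} if $M(G)=\sup_{g\in G}|g|<\infty$. It is {\it unitarizable} if $SGS^{-1}$ consists of unitary operators for some $S\in{\rm GL}(H)$, that is, if $G$ preserves an equivalent scalar product. It is {\it irreducible} if its only closed invariant subspaces are $0$ and $H$. The kernel of the natural map of $G$ to the Calkin algebra is the normal subgroup
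$$G_{\cal K}=G\cap(1+{\cal K}).$$

\noin {\bf Theorem 1.} {\sl Every bounded group $G\subset {\bf C}1+{\cal K}$ is unitarizable. More generally, a bounded group $G$ is unitarizable whenever the discrete group $G/G_{\cal K}$ is amenable. The similarity $S$ can be chosen so that $|S|\,|S^{-1}|\le M(G)^2$.}\bigskip

This result belongs to the similarity problem for groups. Sz.-Nagy [17] unitarized bounded cyclic groups, and Day [4] and Dixmier [6] bounded amenable groups. Ehrenpreis and Mautner [7] found the first non-unitarizable example; see [12] for a survey. The examples of Pytlik and Szwarc [13] and of Bo\.zejko and Fendler [3] show that a non-unitarizable bounded representation may differ from a unitary one only by operators of finite rank. On the other hand, bounded groups of finite rank perturbations of {\it the identity} are unitarizable, because their finitely generated subgroups are relatively compact. This leaves the following question:

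\smallskip

{\sl Is every bounded group of compact perturbations of the identity unitarizable?}

\smallskip

\noin Theorem 1 answers it affirmatively. To our knowledge the answer was unknown even for two generators. The finite rank argument does not carry over, since finite rank approximations of the generators need not generate a bounded group.

For an irreducible group a single compact perturbation is enough.\bigskip

\noin {\bf Theorem 2.} {\sl Let $G\subset{\rm GL}(H)$ be a bounded group, and let $Z$ be the subspace of vectors fixed by $G_{\cal K}$. Then

\smallskip

\noin a) $Z$ has a closed $G$-invariant complement on which $G$ is unitarizable;

\smallskip

\noin b) if $G$ is irreducible and contains a non-scalar element of ${\bf C}1+{\cal K}$, then $G$ is unitarizable.}\bigskip

\noin {\bf Corollary.} {\sl An irreducible bounded group which is not unitarizable is mapped injectively into the Calkin algebra.}\bigskip

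To state the underlying fixed point theorem, denote by $\Herm(H)$ the real space of bounded Hermitian forms on $H$. We give it the topology of pointwise convergence on $H\times H$, in which closed bounded sets are compact. An invertible operator $g$ acts on forms by
$$(g\cdot B)(x,y)=B(g^{-1}x,g^{-1}y).$$
An {\it affine action with linear part} $\pi:G\to{\rm GL}(H)$ is an action
$$g*B=\pi(g)\cdot B+b(g),$$
where $b:G\to\Herm(H)$ is {\it a cocycle}, i.e. $b(gh)=b(g)+\pi(g)\cdot b(h)$.\bigskip

\noin {\bf Theorem 3.} {\sl Let $\pi$ be a bounded representation of a group $G$ in $H$ with $\pi(G)\subset 1+{\cal K}$. Let $T\subset\Herm(H)$ be a non-empty closed bounded convex set, invariant under an affine action with linear part $\pi$. Then $G$ has a fixed point in $T$.}\bigskip

Several other finiteness conditions are known to imply similarity. Vasilescu and Zsid\'o [18] unitarized bounded groups in finite von Neumann algebras. Ostrovskii, Shulman and Turowska [11] did so for bounded groups preserving a non-degenerate indefinite form with finitely many negative squares. Gifford [9] proved that amenable {\it algebras} of compact operators are similar to $C^*$-algebras. Ferenczi and Rosendal [8] studied groups of Banach space isometries which are finite rank or inessential perturbations of the identity, by means of spectral theory and ergodic decompositions. We use these tools too.

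The main step of our proof produces finite rank perturbations of the identity in an ultrapower of the group. It draws on three older ideas. Iterating commutators near the identity goes back to the proofs of the theorems of Jordan, Bieberbach and Zassenhaus. Obtaining one-parameter groups from small elements is standard in Hilbert's fifth problem; see [10] for the nonstandard version. Extracting finite rank operators from the spectrum of the adjoint action is familiar for Lie algebras of compact operators; see [15]. Lemma 2.2 below makes it possible to combine them when no Lie algebra is given.

Section 1 collects the facts on fixed points and invariant forms that we need. Section 2 contains the main step. Theorem 3 is proved in Section 3, and Theorems 1 and 2 in Section 4. The last section gives an application to derivations, some examples and a problem.

\section{Fixed points and invariant forms}

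We use two classical theorems.\bigskip

\noin {\bf 1.1. Theorem} (Ryll-Nardzewski [14]). {\sl A group of affine isometries of a Banach space which preserves a non-empty weakly compact convex set has a fixed point in that set.}\bigskip

\noin {\bf 1.2. Theorem} (Jacobs--de Leeuw--Glicksberg; see [5], and [2] for arbitrary groups). {\sl If a bounded group of operators in a reflexive space has no non-zero finite dimensional invariant subspace, then its closure in the weak operator topology contains $0$.}\bigskip

The argument in the next lemma is well known. For groups generated by reflections it appears in [16, Lemma 4.2].\bigskip

\noin {\bf 1.3. Lemma.} {\sl Let $\Gamma\subset{\rm GL}(H)$ be a bounded norm closed group, and put
$$N=\{n\in\Gamma\,|\,n-1 \mbox{ has finite rank}\}.$$
Let $\Gamma$ act affinely on $\Herm(H)$, with its natural linear part and a norm continuous cocycle. Then every non-empty closed bounded convex $N$-invariant set contains a fixed point of $N$. In particular, $N$ is unitarizable.}\bigskip

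\noin {\sl Proof.} Let $n_1,\dots,n_k\in N$. The operators with range in $\sum_i{\rm Im}\,(n_i-1)$ which vanish on $\bigcap_i{\rm Ker}\,(n_i-1)$ form a finite dimensional algebra $A$. The group generated by the $n_i$ lies in $1+A$, so its closure is a compact subgroup of $N$. Averaging over the Haar measure gives a common fixed point of the $n_i$ in the given set. By compactness of this set, $N$ has a fixed point in it.

For the last assertion take the zero cocycle and the closed convex hull of the orbit of the scalar product. \eop\bigskip

Now let $N\subset 1+{\cal K}$ be a unitary group, and let $Z$ be its subspace of fixed vectors. The operators $n-1$, $n\in N$, generate a $C^*$-algebra of compact operators with null space $Z$. Hence $Z^\perp$ is an orthogonal sum of irreducible representations of $N$, each occurring with finite multiplicity [1, \S 1.4]. Write
\begin{equation}
H=Z\oplus\bigoplus_{i\in I}W_i,
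\end{equation}
where the $W_i$ are the isotypic components of $Z^\perp$.\bigskip

\noin {\bf 1.4. Lemma.} {\sl a) For each $i$, the restrictions to $W_i\times H$ of the $N$-invariant forms make up a finite dimensional space.

\noin b) An invertible operator $g$ normalizing $N$ preserves $Z$ and permutes the $W_i$.

\noin c) If $G\subset 1+{\cal K}$ is a finitely generated group normalizing $N$, then every orbit of $G$ in $I$ is finite.}\bigskip

\noin {\sl Proof. a.} An invariant form is given by an operator commuting with $N$. This operator preserves $W_i$. The commutant of $N|W_i$ is finite dimensional by Schur's lemma.

\noin {\sl b.} Clearly $gZ=Z$, and $g$ permutes the minimal closed $N$-invariant subspaces on which $N$ acts non-trivially. If $U$ intertwines the actions of $N$ on two such subspaces $V,V'$, then $gUg^{-1}$ intertwines its actions on $gV,gV'$. Thus $gW_i\subset W_j$ for some $j$. The same argument for $g^{-1}$ gives equality.

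\noin {\sl c.} If $gW_i\ne W_i$, then $gx\perp x$ for all $x\in W_i$, and so $|gx-x|\ge|x|$. Since $g-1$ is compact, this happens for finitely many $i$ only. Therefore the generators, and with them the whole group, fix every index outside a finite set. \eop

\section{Commutators near the identity}

In this section $G\subset{\rm GL}(H)$ is a bounded group. We use the equivalent norm
$$\|x\|=\sup_{g\in G}|gx|$$
and the corresponding norms of operators and forms. The elements of $G$ are isometries for this norm. For $a\in G$ put
$$(\Ad a)u=aua^{-1},\qquad \delta_a=\Ad a-1 .$$
Then $\Ad a$ is an invertible isometry of the algebra of bounded operators.

Let $A$ be the Wiener algebra of functions of $z=e^{i\theta}$, $|\theta|\le\pi$, with the norm $\|f\|_A=\sum|\hat f(n)|$. The map
$$f\longmapsto f(\Ad a)=\sum_n\hat f(n)(\Ad a)^n$$
is a contractive homomorphism. For $0<\rho\le1$ let $\chi_\rho$ equal $0$ for $|\theta|\le\rho$, equal $1$ for $|\theta|\ge2\rho$, and be linear in $\theta$ on the two remaining intervals. Put $\varphi_\rho=\chi_{\rho/2}/(z-1)$. Then
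\begin{equation}
\chi_\rho=\varphi_\rho\,\chi_\rho\,(z-1).
\end{equation}

\noin {\bf 2.1. Lemma.} {\sl There is an absolute constant $K\ge1$ such that for $0<\rho\le 1$}
$$\|\chi_\rho\|_A\le K,\qquad\|(1-\chi_\rho)(z-1)\|_A\le K\rho,\qquad\|\varphi_\rho\|_A\le K/\rho .$$

\noin {\sl Proof.} Split the Fourier series of a Lipschitz function $f$ at $|n|=1/\rho$. The Cauchy--Schwarz inequality gives
$$\|f\|_A\le C\,(\rho^{-1/2}\|f\|_2+\rho^{1/2}\|f'\|_2).$$
For the functions $1-\chi_\rho$, $(1-\chi_\rho)(z-1)$ and $\varphi_\rho$, the pair $(\|f\|_2,\|f'\|_2)$ is bounded by a constant multiple of
$$(\rho^{1/2},\rho^{-1/2}),\qquad(\rho^{3/2},\rho^{1/2}),\qquad(\rho^{-1/2},\rho^{-3/2}),$$
respectively. \eop\bigskip

The next lemma says that if $a$ commutes with small elements to the first order, then it commutes with them exactly.\bigskip

\noin {\bf 2.2. Lemma.} {\sl Let $a\in G$. Suppose that for each $\epsilon>0$ there is $\eta>0$ such that
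$$\|\delta_a c\|\le\epsilon\|c-1\|\qquad\mbox{whenever } c\in G,\ \|c-1\|\le\eta .$$
Then $a$ commutes with all elements of $G$ sufficiently close to $1$.}\bigskip

\noin {\sl Proof.} Write $\delta=\delta_a$. Choose $\eta<1/(4K)$ corresponding to $\epsilon=1/(4K^2)$. Suppose that $c_0\in G$ satisfies $\|c_0-1\|\le\eta$ and $\delta c_0\ne0$. Define
$$c_{k+1}=ac_ka^{-1}c_k^{-1},\qquad u_k=c_k-1,\qquad t_k=\|u_k\| .$$
We have
\begin{equation}
\delta u_k=u_{k+1}c_k=u_{k+1}+u_{k+1}u_k .
\end{equation}
In particular, $t_{k+1}=\|\delta u_k\|\le\epsilon t_k$, so that $t_k\to0$.

Put $r_k=t_{k+1}/t_k$, with $r_k=0$ if $t_k=0$. By the hypothesis $r_k\to0$, while $r_0>0$. Hence this sequence attains its maximum $r$, and $0<r\le\epsilon$. Discarding finitely many terms, we may assume that $r_0=r$. Then
\begin{equation}
t_kt_{k+1}\le r^{2k}t_0t_1\qquad(k\ge0).
\end{equation}

Let
$$\rho=\frac r{2K},\qquad Q=\chi_\rho(\Ad a),\qquad L=\frac K\rho=\frac{2K^2}r .$$
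Note that $Lr^2\le1/2$. By Lemma 2.1,
$$\|(1-Q)\delta u_0\|\le K\rho t_0=t_1/2,$$
and therefore
\begin{equation}
\|Q\delta u_0\|\ge t_1/2 .
\end{equation}
On the other hand, (2) and (3) give
$$\|Qu_k\|\le L\|Q\delta u_k\|,\qquad \|Q\delta u_k\|\le\|Qu_{k+1}\|+Kt_kt_{k+1}.$$
Applying these inequalities in turn, we obtain for every $j$
$$\|Q\delta u_0\|\le KL^jt_{j+1}+K\sum_{k=0}^jL^kt_kt_{k+1}.$$
The first term tends to $0$, because $r_k\to0$. By (4), the second is at most $2Kt_0t_1$. Since $t_0<1/(4K)$ and $t_1>0$, this contradicts (5). \eop\bigskip

\noin {\bf 2.3. Lemma.} {\sl Suppose that $H\ne0$, that $G\subset1+{\cal K}$ is finitely generated, and that $G$ has no non-zero finite dimensional invariant subspace. Then there exist $a\in G$, $\epsilon>0$ and $c_n\in G\setminus\{1\}$ such that}
$$\|c_n-1\|\to0,\qquad\|\delta_ac_n\|\ge\epsilon\|c_n-1\| .$$

\noin {\sl Proof.} Assume the contrary, and let $F$ be a finite generating set. Lemma 2.2 applies to each $a\in F$. Thus all elements of $G$ sufficiently close to $1$ are central.

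By Theorem 1.2, zero lies in the weak closure of $G$, and hence in that of the group of adjoints. So the latter group has no non-zero finite dimensional invariant subspace either. The same is then true of the group $\{g\oplus(g^{-1})^*\,|\,g\in G\}$ acting in $H\oplus H$. Applying Theorem 1.2 to this group, we get a net $g_\alpha\in G$ such that both $g_\alpha$ and $g_\alpha^{-1}$ tend weakly to $0$.

Let $a,h\in F$ and $h_\alpha=g_\alpha hg_\alpha^{-1}$. Since $a-1$ and $h-1$ are compact,
\begin{align*}
\|ah_\alpha a^{-1}h_\alpha^{-1}-1\|&=\|ah_\alpha-h_\alpha a\|\\
&\le\|(a-1)g_\alpha(h-1)\|+\|(h-1)g_\alpha^{-1}(a-1)\|\longrightarrow0 .
\end{align*}
For some $\alpha$, therefore, the two generating sets $F$ and $g_\alpha Fg_\alpha^{-1}$ commute modulo the centre. It follows that $G$ is nilpotent.

The group $G$ is non-trivial, so it has a central element $w\ne1$. By Gelfand's theorem, an invertible isometry with spectrum $\{1\}$ is the identity. Hence the compact operator $w-1$ has a non-zero eigenvalue. Its eigenspace is finite dimensional and $G$-invariant, a contradiction. \eop\bigskip

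\noin {\bf 2.4.} {\sl Notation.} Fix a free ultrafilter ${\cal U}$ on ${\bf N}$, and let $\hat H$ be the ultrapower of $(H,\|\cdot\|)$. It is isomorphic to a Hilbert space, and it contains $H$ as the subspace of constant sequences. A bounded sequence of operators $u_n$ defines an operator $(u_n)_{\cal U}$ in $\hat H$ of norm $\lim_{\cal U}\|u_n\|$.

Let $\Gamma$ be the norm closure of $\{(g_n)_{\cal U}\,|\,g_n\in G\}$. This is a group of isometries of $\hat H$, and we regard $G$ as its subgroup. Put
$$N=\{n\in\Gamma\,|\,n-1\mbox{ has finite rank}\}.$$
This is a normal subgroup of $\Gamma$.

If $k$ is a compact operator in $H$ and $(x_n)$ is bounded, then $kx_n$ converges in norm along ${\cal U}$. Consequently, for $g\in G\cap(1+{\cal K})$ the operator $g-1$ is compact in $\hat H$, and
\begin{equation}
(g-1)\hat H\subset H .
\end{equation}

\noin {\bf 2.5. Proposition.} {\sl Under the assumptions of Lemma 2.3 there exist $a\in G$ and $n\in N$ such that $an\ne na$.}\bigskip

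\noin {\sl Proof.} Let ${\mathfrak g}$ be the set of bounded operators $D$ in $\hat H$ such that $e^{sD}\in\Gamma$ for all real $s$. Since $\Gamma$ is closed, the Lie product formula shows that ${\mathfrak g}$ is a closed real linear space. It is invariant under conjugation by $\Gamma$.

Take $a,\epsilon,c_n$ from Lemma 2.3, and put
$$u_n=c_n-1,\qquad t_n=\|u_n\|,\qquad D=(u_n/t_n)_{\cal U}.$$
Then $\|D\|=1$ and $\|\delta_aD\|\ge\epsilon$. For $s\ge0$ let $m_n$ be the integer part of $s/t_n$. Comparison of power series gives
$$\|c_n^{m_n}-e^{m_nu_n}\|\le e^{m_nt_n}-(1+t_n)^{m_n}\longrightarrow0 .$$
Hence $e^{sD}=(c_n^{m_n})_{\cal U}\in\Gamma$. Taking inverses, we see that $D\in{\mathfrak g}$.

Choose $\rho\in(0,1]$ with $K\rho<\epsilon$, and let
$$Q=\chi_\rho(\Ad a),\qquad D'=QD .$$
The function $\chi_\rho$ is real and even, so its Fourier coefficients are real. Therefore $D'\in{\mathfrak g}$. By Lemma 2.1, $\|\delta_aD-\delta_aD'\|\le K\rho$, and so $\delta_aD'\ne0$.

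We show that $D'$ has finite rank. Put $L=K/\rho$. Since $a-1$ is compact in $\hat H$, there is a finite rank Riesz projection $P$ such that, with $P'=1-P$, the operator $k=(a-1)P'$ has spectral radius less than $1/(2L)$. Let ${\cal E}$ be the space of operators $u$ with $u=P'uP'$. It is invariant under $\Ad a$, and
$$\delta_au=(ku-uk)a^{-1}\qquad(u\in{\cal E}).$$
The three multiplication operators in this formula commute. Hence $\delta_a|{\cal E}$ has spectral radius less than $1/L$. Iterating (2), we get
$$\|Q|{\cal E}\|\le KL^j\,\|\delta_a^j|{\cal E}\|\longrightarrow0\qquad(j\to\infty).$$
Thus $P'D'P'=Q(P'DP')=0$, and $D'=PD'+P'D'P$ has finite rank.

It follows that $e^{sD'}\in N$ for all real $s$. As $\delta_aD'\ne0$, one of these operators does not commute with $a$. \eop

\section{Proof of Theorem 3}

We first check that a bounded cocycle is automatically continuous. The norms are those of Section 2, taken for the group $\pi(G)$.\bigskip

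\noin {\bf 3.1. Lemma.} {\sl Let $\pi$ be a bounded representation and $b$ a cocycle with $\|b(g)\|\le\beta$ for all $g$. Then}
$$\|b(g)-b(h)\|\le4\beta\,\|\pi(g)-\pi(h)\| .$$

\noin {\sl Proof.} Since $b(g)-b(h)=\pi(h)\cdot b(h^{-1}g)$, we may assume that $h=1$. Put $t=\|\pi(g)-1\|$. For any form $B$ we have $\|\pi(g)^j\cdot B-B\|\le2jt\|B\|$. The identity $b(g^m)=\sum_{j<m}\pi(g)^j\cdot b(g)$ therefore gives
$$\beta\ge\|b(g^m)\|\ge m\,(1-(m-1)t)\,\|b(g)\| .$$
If $t=0$, let $m\to\infty$. Otherwise choose $m$ with $(m-1)t\le1/2<mt$. \eop\bigskip

\noin {\bf 3.2.} {\sl Reductions.} Since $T$ is compact, it suffices to prove Theorem 3 for finitely generated $G$. By Zorn's lemma we may assume that $T$ is minimal among the non-empty closed convex invariant sets. Suppose that $T$ has more than one point. The subspace
$$R=\{x\in H\,|\,B(x,\cdot)=B'(x,\cdot)\mbox{ for all }B,B'\in T\}$$
is then closed, invariant and different from $H$.

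Fix $B_0\in T$. The elements of $T-B_0$ may be regarded as forms on $H/R$. The transported action on this set has the cocycle $g\mapsto g*B_0-B_0$, whose values are also forms on $H/R$. The quotient representation is bounded and takes values in $1+{\cal K}$. Replacing $H$ by $H/R$ and $T$ by $T-B_0$, we may assume that $H\ne0$ and $R=0$. By minimality, we now have the following property:

\smallskip

\noin $(*)$ {\sl If $T'\subset T$ is non-empty, closed, convex and invariant, and $B(x,\cdot)$ is the same for all $B\in T'$, then $x=0$.}

\smallskip

The cocycle $b$ is bounded, since $T$ is. By Lemma 3.1 it factors through $\pi(G)$, so we identify $G$ with $\pi(G)$.\bigskip

\noin {\bf 3.3. Lemma.} {\sl In the situation of 3.2, $G$ has no non-zero finite dimensional invariant subspace.}\bigskip

\noin {\sl Proof.} Let $F$ be a finite dimensional invariant subspace. The bounded sesquilinear forms on $F\times H$ make up a reflexive space. The group $G$ acts on it by affine isometries, with the cocycle $b$ restricted to $F\times H$. Restriction of forms maps $T$ equivariantly and continuously onto a weakly compact convex subset of this space. By Theorem 1.1 this subset contains a fixed point. Property $(*)$, applied to the preimage of that point, gives $F=0$. \eop\bigskip

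\noin {\bf 3.4.} {\sl Passing to the ultrapower.} Let $\hat H,\Gamma,N$ be as in 2.4. A bounded sequence of forms $B_n$ defines a form on $\hat H$ by
$$(B_n)_{\cal U}\big((x_n),(y_n)\big)=\lim_{\cal U}B_n(x_n,y_n).$$
By Lemma 3.1, the formula $\hat b((g_n)_{\cal U})=(b(g_n))_{\cal U}$ defines a Lipschitz cocycle, which extends to $\Gamma$. Thus $\Gamma$ acts affinely on $\Herm(\hat H)$.

Let $\hat T$ be the closure of $\{(B_n)_{\cal U}\,|\,B_n\in T\}$. It is a compact convex $\Gamma$-invariant set. Since $T$ is compact, restriction to $H\times H$ is a continuous affine $G$-equivariant map
$$\sigma:\hat T\longrightarrow T .$$
By Lemma 1.3, the set $\hat T^N$ of fixed points of $N$ in $\hat T$ is non-empty. It is compact and convex, and it is $G$-invariant because $G$ normalizes $N$.\bigskip

\noin {\bf 3.5.} {\sl End of the proof.} By Lemma 1.3, $N$ is unitary for some equivalent scalar product in $\hat H$. Take the corresponding decomposition (1),
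$$\hat H=Z\oplus\bigoplus_iW_i .$$
Lemma 3.3 and Proposition 2.5 provide $a\in G$ and $n\in N$ with $ana^{-1}\ne n$. Both $ana^{-1}$ and $n$ belong to $N$, so they agree on $Z$. If $a$ were the identity on $Z^\perp$, they would agree on $Z^\perp$ too. Hence $a$ is not the identity on some $W_i$.

Let $W$ be the sum of the subspaces $gW_i$, $g\in G$. By Lemma 1.4.c this is a finite sum of isotypic components. By (6),
\begin{equation}
0\ne(a-1)W_i\subset W\cap H .
\end{equation}

The difference of two points of $\hat T^N$ is an $N$-invariant form. By Lemma 1.4.a, restriction to $W\times\hat H$ therefore maps $\hat T^N$ onto a finite dimensional compact convex set $C$. Since $W$ is $G$-invariant, $G$ acts on $C$ by affine bijections. These fix the centroid of $C$.

Let $T''\subset\hat T^N$ be the preimage of the centroid. Then $T'=\sigma(T'')$ is a non-empty closed convex invariant subset of $T$. All its forms agree on $(W\cap H)\times H$. By $(*)$ we get $W\cap H=0$, contrary to (7). This proves Theorem 3. \eop

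\section{Proofs of Theorems 1 and 2}

\noin {\bf 4.1.} {\sl Proof of Theorem 1.} Put $M=M(G)$, and let $T$ be the closed convex hull of the $G$-orbit of the scalar product. Every $B\in T$ satisfies
$$M^{-2}|x|^2\le B(x,x)\le M^2|x|^2 .$$
By Theorem 3, the set of fixed points of $G_{\cal K}$ in $T$ is non-empty. It is compact and convex, and the amenable group $G/G_{\cal K}$ acts on it by continuous affine maps. Hence $G$ fixes some $B\in T$.

Write $B(x,y)=\langle Sx,Sy\rangle$ with $S$ positive. Then $SGS^{-1}$ is unitary, $|S|\le M$ and $|S^{-1}|\le M$. Finally, if $G\subset{\bf C}1+{\cal K}$, then $G/G_{\cal K}$ is abelian, and so amenable. \eop\bigskip

\noin {\bf 4.2.} {\sl Proof of Theorem 2. a.} By Theorem 1 we may choose an equivalent scalar product $q$ for which $G_{\cal K}$ is unitary. Let $M$ be the bound of $G$ in the new norm, and take the decomposition (1) for $N=G_{\cal K}$. By Lemma 1.4.b, $G$ permutes the $W_i$ and preserves $Z^\perp$.

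All the forms $g\cdot q$, $g\in G$, are $G_{\cal K}$-invariant. Let $C_i$ be the closed convex hull of their restrictions to $W_i\times W_i$. It is compact and finite dimensional by Lemma 1.4.a. Its centroid $q_i$ satisfies
$$M^{-2}q\le q_i\le M^2q\qquad\mbox{on }W_i .$$
If $gW_i=W_j$, then $g$ maps $C_i$ affinely onto $C_j$, and so it maps $q_i$ to $q_j$. Therefore $\bigoplus_iq_i$ is an equivalent $G$-invariant scalar product on $Z^\perp$.

\smallskip

\noin {\sl b.} In finite dimension Theorem 1 applies, so let $\dim H=\infty$. If $\lambda1+k\in G$ with $0\ne k\in{\cal K}$, then $\lambda$ lies in the spectrum of this element, and so $|\lambda|=1$. Adjoin to $G$ the scalars of modulus one. The new group is bounded and irreducible, and it contains $1+\lambda^{-1}k$. Its subspace $Z$ is invariant and different from $H$. Hence $Z=0$, and (a) applies. \eop\bigskip

\noin {\bf 4.3.} {\sl Proof of the Corollary.} If $G$ is irreducible and $G_{\cal K}\ne\{1\}$, then $Z=0$, and $G$ is unitarizable by Theorem 2.a. \eop\bigskip

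\noin {\bf 4.4.} {\sl Remark.} Theorems 1 and 2 also hold in real Hilbert spaces. One complexifies and takes the real part of the invariant scalar product. The complement in Theorem 2.a is the closed span of the ranges of the operators $n-1$, $n\in G_{\cal K}$, so it is defined over the reals. In part (b) one has $\lambda=\pm1$.

\section{An application: derivations}

\noin {\bf 5.1. Proposition.} {\sl Let $\pi$ be a unitary representation of a group $G$ with $\pi(G)\subset1+{\cal K}$. Let $d$ be a bounded map from $G$ to the bounded operators in $H$ such that
$$d(gh)=d(g)\pi(h)+\pi(g)d(h).$$
Then $d(g)=X\pi(g)-\pi(g)X$ for some bounded operator $X$.}\bigskip

\noin {\sl Proof.} The map $b(g)=d(g)\pi(g)^{-1}$ is a bounded cocycle for the action by conjugation. So are its real and imaginary parts, which we identify with cocycles in $\Herm(H)$. For each of them, apply Theorem 3 to the closed convex hull of the orbit of $0$. Combining the two fixed points, we obtain $X$ with $b(g)=X-\pi(g)X\pi(g)^{-1}$. \eop\bigskip

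\noin {\bf 5.2.} {\it Examples.}

\medskip

\noin 1) The similarity in Theorem 1 cannot always be chosen in ${\bf C}1+{\cal K}$. Fix a non-unitary involution $r$ of ${\bf C}^2$, and let $H=\ell_2({\bf C}^2)$. Let $G$ consist of the operators which act as $r$ on finitely many coordinates and as the identity on the others. If $S\in\lambda1+{\cal K}$ is invertible, then $\lambda\ne0$ and the diagonal blocks of $S^*S$ tend to $|\lambda|^2 1$. If $S$ unitarized $G$, each block would define an $r$-invariant form, and in the limit $r$ would be unitary.

\medskip

\noin 2) In Theorem 1 it is not enough that the image of $G$ in the Calkin algebra be unitary. The non-unitarizable representations of free groups in [3], [13] have this property.

\medskip

\noin 3) Irreducibility is needed in Theorem 2.b. If $G_0$ is a non-unitarizable bounded group in $H_0$, then the group $G_0\times\{\pm1\}$ in $H_0\oplus{\bf C}$ contains a reflection and is not unitarizable.\bigskip

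The following question asks for a common extension of Theorem 1 and the theorem of Vasilescu and Zsid\'o. Our proof does not answer it, since Lemmas 1.3 and 1.4 rely on finite dimension.\medskip

\noin {\bf 5.3.} {\it Problem.} Let ${\cal M}$ be a factor of type ${\rm II}_\infty$, and let ${\cal J}$ be the closed ideal generated by its finite projections. Is every bounded group contained in $1+{\cal J}$ unitarizable?

\bigskip

\begin{center}{\LARGE References}\end{center}

\noin [1] W. Arveson, {\em An invitation to $C^*$-algebras}, Springer, New York, 1976.

\noin [2] J.F. Berglund, H.D. Junghenn, P. Milnes, {\em Analysis on semigroups}, Wiley, New York, 1989.

\noin [3] M. Bo\.zejko, G. Fendler, {\em Herz--Schur multipliers and uniformly bounded representations of discrete groups}, Arch. Math., 57 (1991), 290--298.

\noin [4] M.M. Day, {\em Means for the bounded functions and ergodicity of the bounded representations of semi-groups}, Trans. Amer. Math. Soc., 69 (1950), 276--291.

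\noin [5] K. de Leeuw, I. Glicksberg, {\em Applications of almost periodic compactifications}, Acta Math., 105 (1961), 63--97.

\noin [6] J. Dixmier, {\em Les moyennes invariantes dans les semi-groupes et leurs applications}, Acta Sci. Math. Szeged, 12 (1950), 213--227.

\noin [7] L. Ehrenpreis, F.I. Mautner, {\em Uniformly bounded representations of groups}, Proc. Nat. Acad. Sci. USA, 41 (1955), 231--233.

\noin [8] V. Ferenczi, C. Rosendal, {\em On isometry groups and maximal symmetry}, Duke Math. J., 162 (2013), 1771--1831.

\noin [9] J.A. Gifford, {\em Operator algebras with a reduction property}, J. Aust. Math. Soc., 80 (2006), 297--315.

\noin [10] J. Hirschfeld, {\em The nonstandard treatment of Hilbert's fifth problem}, Trans. Amer. Math. Soc., 321 (1990), 379--400.

\noin [11] M.I. Ostrovskii, V.S. Shulman, L. Turowska, {\em Unitarizable representations and fixed points of groups of biholomorphic transformations of operator balls}, J. Funct. Anal., 257 (2009), 2476--2496.

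\noin [12] G. Pisier, {\em Similarity problems and completely bounded maps}, 2nd ed., Lecture Notes in Math. 1618, Springer, Berlin, 2001.

\noin [13] T. Pytlik, R. Szwarc, {\em An analytic family of uniformly bounded representations of free groups}, Acta Math., 157 (1986), 287--309.

\noin [14] C. Ryll-Nardzewski, {\em On fixed points of semigroups of endomorphisms of linear spaces}, Proc. Fifth Berkeley Symp. Math. Statist. Probab., Vol. II, Part 1, 1967, 55--61.

\noin [15] V.S. Shulman, Yu.V. Turovskii, {\em Joint spectral radius, operator semigroups, and a problem of W. Wojty\'nski}, J. Funct. Anal., 177 (2000), 383--441.

\noin [16] A. Skorik, M. Zaidenberg, {\em On isometric reflexions in Banach spaces}, arXiv preprint, 1995.

\noin [17] B. Sz.-Nagy, {\em On uniformly bounded linear transformations in Hilbert space}, Acta Sci. Math. Szeged, 11 (1947), 152--157.

\noin [18] F.-H. Vasilescu, L. Zsid\'o, {\em Uniformly bounded groups in finite $W^*$-algebras}, Acta Sci. Math. Szeged, 36 (1974), 189--192.

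\end{document}
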